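\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{art}[thm]{}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ecal}{{\mathscr E}}
\newcommand{\Ncal}{{\mathscr N}}
\newcommand{\Ocal}{{\mathscr O}}
\newcommand{\Ucal}{{\mathscr U}}
\newcommand{\Vcal}{{\mathscr V}}
\newcommand{\trdeg}{{\rm trdeg}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\proof}{\noindent{\bf Proof: \/}}
\newcommand{\qed}{{\hfill $\square$}}

\title{The gonality of a common cover \linebreak of independent elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

All fields in this paper have characteristic $0$, and a curve is smooth, projective and geometrically irreducible. The gonality of a curve is the least degree of a non-constant morphism to $\PP^1$. We call complex elliptic curves $E_1,\dots,E_r$ {\it independent} if their $j$-invariants are algebraically independent over $\Q$. A very general $r$-tuple has this property.

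Curves on a very general abelian variety of large dimension $g$ have large gonality. Pirola \cite{Pi} excluded hyperelliptic curves for $g\geq 3$, and Alzati and Pirola \cite{AP} excluded trigonal curves for $g\geq 4$. Voisin \cite{Vo} proved that the least gonality tends to infinity with $g$, which answered a question from \cite{BDELU}. Martin \cite{Mar} obtained the linear lower bound $\frac{2}{3}g+1$.

We study the same problem for a product $E_1\times\dots\times E_r$. Here the factors have gonality $2$, so one considers the curves which generate the product. In other words, we ask for the least gonality of a curve which covers all the $E_j$. For $r=2$ there are hyperelliptic covers, and such curves have been used to find simultaneous quadratic twists of positive rank \cite{KW}. For large $r$, a fibre product over $\PP^1$ gives the upper bound $2^{r-1}$. The results quoted above give no lower bound, and we have found none in the literature which grows with $r$. Our main result is a linear one:

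\begin{thm}\label{main}
Let $E_1,\dots,E_r$ be independent elliptic curves and let $C$ be a complex curve of gonality $k$ with a non-constant morphism to every $E_j$. Then
$$r\leq 19k-13.$$
\end{thm}

There is no hypothesis on the genus of $C$ or on the degrees of the morphisms. In the language of \cite{BDELU}, the product of the $E_j$ has covering gonality $2$ and connecting gonality greater than $r/19$. We do not determine the true order of growth, which lies between linear and exponential.

The theorems on very general abelian varieties are proved by showing that effective zero-cycles of small degree cannot move in their rational equivalence class. This is false for products. For every $r$, there is a one-parameter family of effective zero-cycles of degree $2$ on $E_1\times\dots\times E_r$ which moves in every factor and has constant class in the rational Chow group (Example \ref{Legendre}). A proof of Theorem \ref{main} must therefore use that the fibres of $C\to\PP^1$ are parametrized by a rational curve, and not only that they are rationally equivalent.

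Ekedahl and Serre \cite{ES} asked in which genera there are curves whose Jacobian is completely decomposable, i.e.\ isogenous to a product of elliptic curves. Theorem \ref{main} bounds the number of moduli of such curves in terms of the gonality alone:

\begin{cor}\label{moduli}
Let $C$ be a complex curve of gonality $k$. The $j$-invariants of the elliptic curves covered by $C$ generate a field of transcendence degree at most $19k-13$ over $\Q$. A subvariety of the moduli space $M_g$ which consists of curves of gonality at most $k$ with completely decomposable Jacobian has dimension at most $19k-13$.
\end{cor}

The proof of Theorem \ref{main} has two parts. In \S 3, we use Mumford's method of differential forms \cite{Mu} to show that the image of a generic fibre of $C\to\PP^1$ in any partial product depends, up to translation, on fewer than $4k$ parameters besides the moduli of the factors. After discarding fewer than $8k$ factors, we can then vary each remaining $E_j$ while keeping the image of the fibre in the others fixed. The Manin map, recalled in \S 2, turns this variation into a rational function $\mu_j$ on $C$ (see \S 4).

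In \S 5, we compare the poles of the $\mu_j$ with the branch points of a cover of $\PP^1$ in two ways. The poles of at most $k-1$ of these functions bound the number of branch points from above, while the poles of most of the others add up to a bound from below. Theorem \ref{main} follows in \S 6. In \S 7, we extend it by specialization to products of very general curves and of very general abelian varieties. Two lemmas from linear algebra are proved in the appendix.

\vspace{3mm}
\centerline{\it Terminology}

The cardinality of a finite set $S$ is $|S|$. Transcendence degrees and K\"ahler differentials are taken over $\Q$ unless another base is indicated. If $N$ is a subfield of a given algebraically closed field, then $\overline N$ is its algebraic closure in that field. A subbundle is a subsheaf with locally free quotient. For a point $b$ of the projective line with coordinate $t$, we use the local parameter $\pi_b:=t-b$, and $\pi_\infty:=1/t$.

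\section{The Manin map}

This section collects the facts about the Manin map which are used later. They are classical.

\begin{art}\rm\label{Manin map}
Let $E$ be the Legendre curve $y^2=x(x-1)(x-\tau)$ over the rational function field $\Q(\tau)$. The periods of $dx/y$ span the solution space of the Picard--Fuchs operator
$$\Pi:=\tau(1-\tau)\frac{d^2}{d\tau^2}+(1-2\tau)\frac{d}{d\tau}-\frac14 .$$
For every extension field $L$ of $\Q(\tau)$ and every derivation $D$ of $L$ with $D\tau=1$, Manin \cite{Man} constructed a map $\mu_D:E(L)\to L$ with the following properties:
\begin{itemize}
\item[(a)] It is a group homomorphism, and it commutes with embeddings of differential fields over $\Q(\tau)$.
\item[(b)] If $L$ is algebraic over $\C(\tau)$ and $D=d/d\tau$, then $\mu_D(P)=\Pi u$ for every local branch $u$ of the elliptic logarithm $\int_0^P dx/y$.
\item[(c)] Let $U$ be an affine open subset of $E$ with an \'etale coordinate $\zeta$. There are $\alpha_0,\dots,\alpha_3\in\Ocal(U)$ such that for $P\in U(L)$ and $z:=\zeta(P)$,
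$$\mu_D(P)=\alpha_3(P)\,D^2z+\alpha_2(P)\,(Dz)^2+\alpha_1(P)\,Dz+\alpha_0(P).$$
\end{itemize}
Manin's explicit formula gives (c) with rational functions $\alpha_i$. To see that they are regular on $U$, write the elliptic logarithm locally as a holomorphic function $u(\zeta,\tau)$ and apply the chain rule in (b). This expresses the $\alpha_i$ through $u$ and its partial derivatives.
\end{art}

We need Manin's theorem of the kernel in the following form, which allows arbitrary constant coefficients. We include the standard argument.

\begin{prop}\label{kernel}
Let $N$ be an algebraically closed field of finite transcendence degree, let $\tau$ be transcendental over $N$ and let $D$ be the derivation of $\overline{N(\tau)}$ with $DN=0$ and $D\tau=1$. Let $P_1,\dots,P_q\in E(\overline{N(\tau)})$ and $c\in N^q$ satisfy $\sum_i c_i\,\mu_D(P_i)=0$. Then $c$ is an $N$-linear combination of integer vectors $m$ with $\sum_i m_iP_i=0$.
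\end{prop}

\proof We embed $N$ in $\C$. The $P_i$ become sections of the Legendre family over a connected finite \'etale cover $X$ of a Zariski open subset of $\C\setminus\{0,1\}$. Let $\Lambda\subset\Ocal_X^{\rm an}$ be the local system of periods. The exponential sequence attaches to a section $P$ a class $\delta(P)\in H^1(X,\Lambda)$, represented by the differences of local logarithms of $P$.

If $u_i$ is a local logarithm of $P_i$, then $\Pi$ annihilates $\sum c_iu_i$, so this sum is a local section of $\Lambda\otimes\C$. Hence $\sum c_i\delta(P_i)=0$ in $H^1(X,\Lambda)\otimes\C$. It follows that $c$ is an $N$-linear combination of integer vectors $m$ with $\sum m_i\delta(P_i)=0$ in $H^1(X,\Lambda)$.

For such an $m$, the section $P=\sum m_iP_i$ has a global logarithm $u$. For every $n\geq 1$, the exponential of $u/n$ is a holomorphic section of the finite \'etale cover $[n]^{-1}(P)$ of $X$ and is therefore algebraic. So $P$ is divisible by every $n$ in $E(\C(X))$. This group is finitely generated by the theorem of Lang and N\'eron \cite{LN}, and hence $P=0$. \qed

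\section{The transcendence degree of a fibre}

In this section, we fix the notation for the proof of Theorem \ref{main} and we bound the number of parameters of a generic fibre of $C\to\PP^1$.

\begin{art}\rm\label{setting}
We write $E_j$ as the Legendre curve with parameter $\tau_j$. Then $\tau_1,\dots,\tau_r$ are algebraically independent. Let $\varphi:C\to\PP^1$ be a morphism of degree $k$. We choose an algebraically closed field $K\subset\C$ of finite transcendence degree which contains the $\tau_j$ and over which $C$, $\varphi$ and the morphisms $C\to E_j$ are defined. From now on, we work over $K$.

The function field $F$ of $C$ has degree $k$ over $K(t)=K(\PP^1)$. Let $L$ be an algebraic closure of $K(t)$ and let $\Sigma$ be the set of the $k$ embeddings $F\to L$ over $K(t)$. Their images generate a finite Galois extension $\tilde F$ of $K(t)$, whose Galois group $G$ acts transitively on $\Sigma$.

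The morphism $C\to E_j$ is a point $x_j\in E_j(F)\setminus E_j(K)$. We put $x_{j\sigma}:=\sigma(x_j)$ for $\sigma\in\Sigma$. The sum of these points lies in $E_j(K(t))=E_j(K)$. Replacing $x_j$ by a suitable positive multiple of $kx_j-\sum_\sigma x_{j\sigma}$, we may assume that
\begin{equation}\label{normalization}
\sum_{\sigma\in\Sigma}x_{j\sigma}=0
\end{equation}
and that the group generated by the points $x_{j\sigma}$, $\sigma\in\Sigma$, is torsion free.
\end{art}

\begin{art}\rm\label{fields}
For $I\subset\{1,\dots,r\}$, let $M_I$ be the smallest algebraically closed subfield of $L$ which contains $\tau_i$ and the coordinates of $x_{i\sigma}$ for all $i\in I$ and all $\sigma\in\Sigma$. It is stable under $\Gal(L/K(t))$.
\end{art}

Voisin \cite{Vo} proved that a family of rationally equivalent effective zero-cycles of degree $k$ on an abelian variety has dimension at most $k-1$. The next result is of the same kind, but the rational equivalence class is allowed to vary.

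\begin{prop}\label{dimension}
For every $I$, we have $\trdeg\,M_I\leq |I|+4k-2$.
\end{prop}

\proof Let $K_0$ be the algebraic closure of $\Q(\tau_i\mid i\in I)$. We view $A:=\prod_{i\in I}E_i$ as an abelian variety over $K_0$ and we put $W:=H^0(A,\Omega^1_{A/K_0})$. The $x_i$ define a $K_0$-morphism $p:C\to A$.

Let $\omega\in\bigwedge^qW$. The trace along $\varphi$ maps regular differential forms to regular differential forms, so the trace of $p^*\omega$ is a global section of
$$\Omega^q_{\PP^1_K/K_0}=\bigl(\Omega^q_{K/K_0}\otimes\Ocal\bigr)\oplus\bigl(\Omega^{q-1}_{K/K_0}\otimes\Ocal(-2)\bigr).$$
Therefore it belongs to $\Omega^q_{K/K_0}$.

Let $F_2$ be the field of fractions of the domain $\tilde F\otimes_K\tilde F$. The two embeddings of $\tilde F$ in $F_2$ send $(x_{i\sigma})_{i\in I}$ to points $p_\sigma$ and $p'_\sigma$ of $A(F_2)$. Since the embeddings agree on $K$, we get
$$\sum_{\sigma\in\Sigma}p_\sigma^*\omega-\sum_{\sigma\in\Sigma}(p'_\sigma)^*\omega=0\quad\text{in }\Omega^q_{F_2/K_0}$$
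for all $q\geq 0$ and all $\omega\in\bigwedge^qW$.

We apply Lemma \ref{classes} to the $2k$ linear maps $p_\sigma^*$ and $(p'_\sigma)^*$ from $W\otimes F_2$ to $\Omega^1_{F_2/K_0}$, with weights $1$ and $-1$ respectively. It gives a subspace of dimension at most $2k-1$, modulo which every congruence class contains equally many maps of the two kinds. So there is a permutation $\beta$ of $\Sigma$ such that the forms
$$p_{g\sigma}^*w-(p'_{\beta(\sigma)})^*w\qquad(\sigma\in\Sigma,\ w\in W)$$
span a space of dimension at most $2k-1$ for $g=1$. The same then holds for every $g\in G$, by applying the automorphism $g\otimes 1$ of $F_2$.

By \eqref{normalization}, we have $\sum_\sigma p_\sigma^*w=0$. After embedding $F_2$ in $\C$, Lemma \ref{average} shows that the forms $p_\sigma^*w$ span a space of dimension at most $4k-2$. This dimension is the transcendence degree of $M_I$ over $K_0$. \qed

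\begin{cor}\label{separation}
There are an algebraically closed subfield $M$ of $L$, stable under $\Gal(L/K(t))$, and a set $J\subset\{1,\dots,r\}$ with the following properties:
\begin{itemize}
\item[(a)] $|J|\geq r-(8k-4)$.
\item[(b)] The $\tau_j$ with $j\in J$ are algebraically independent over $M$.
\item[(c)] For $j\in J$ and $\sigma\in\Sigma$, the point $x_{j\sigma}$ is defined over $\overline{M(\tau_j)}$.
\end{itemize}
\end{cor}

\proof Starting with $I=\emptyset$, we add one index to $I$ as long as this can be done in such a way that $\trdeg\,M_I$ increases by at least $2$. At the end, we put $M:=M_I$. Proposition \ref{dimension} gives $2|I|\leq\trdeg\,M\leq|I|+4k-2$, and hence $\trdeg\,M\leq 8k-4$. A maximal set $J$ with (b) therefore satisfies (a). For $j\in J$, the field $M_{I\cup\{j\}}$ has transcendence degree at most $1$ over $M$, so it is equal to $\overline{M(\tau_j)}$. This proves (c). \qed

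\section{Manin functions}

We fix $M$ and $J$ as in Corollary \ref{separation}. We attach a rational function on $C$ to every $j\in J$, and we use these functions to divide $J$ into three parts.

\begin{art}\rm\label{functions}
For $j\in J$, let $\partial_j$ be the derivation of $\overline{M(\tau_i\mid i\in J)}$ with $\partial_jM=0$, $\partial_j\tau_j=1$ and $\partial_j\tau_i=0$ for $i\neq j$. Using the Manin map of $E_j$, we put
$$\mu_{j\sigma}:=\mu_{\partial_j}(x_{j\sigma})\in\overline{M(\tau_j)}.$$
The group $\Gal(L/K(t))$ preserves $M$ and fixes the $\tau_i$, so it commutes with $\partial_j$. Hence an element $g$ of this group maps $\mu_{j\sigma}$ to $\mu_{j,g\sigma}$. This means that there is a unique function $\mu_j\in F$ with $\sigma(\mu_j)=\mu_{j\sigma}$ for all $\sigma$. Its trace to $K(t)$ is zero by \eqref{normalization}.

For $b\in\PP^1(K)$, let $n_j(b)$ be the least integer $n\geq0$ such that $\pi_b^n\mu_j$ is regular at all points of $\varphi^{-1}(b)$. We put $n_j:=\sum_bn_j(b)$. After renumbering, we assume that
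$$J=\{1,\dots,|J|\}\quad\text{and}\quad n_1\leq n_2\leq\dots\leq n_{|J|}.$$
\end{art}

\begin{art}\rm\label{partition}
We go through $J$ in increasing order and put every index $j$ in one of three sets:
\begin{itemize}
\item[(1)] $j\in J_1$ if $\mu_j$ is not a $K(t)$-linear combination of $\mu_1,\dots,\mu_{j-1}$.
\item[(2)] $j\in J_2$ if $j\notin J_1$ and if some $x_{j\sigma}$ is not defined over $\overline{M_I(\tau_j)}$, where $I:=\{i\in J_2\mid i<j\}$.
\item[(3)] $j\in J_3$ otherwise.
\end{itemize}
\end{art}

\begin{lem}\label{sizes}
We have $|J_1|\leq k-1$ and $|J_2|\leq 4k-2$.
\end{lem}

\proof The $\mu_j$ with $j\in J_1$ are linearly independent elements of trace zero, which gives the first bound. In the situation of (2), the field $M_I$ is contained in $\overline{M(\tau_i\mid i\in I)}$, so $\tau_j$ is transcendental over $M_I$. Adding $j$ to $I$ thus raises $\trdeg\,M_I$ by at least $2$. We get $\trdeg\,M_{J_2}\geq2|J_2|$, and the second bound follows from Proposition \ref{dimension}. \qed

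\begin{art}\rm\label{representations}
We endow $\Q^\Sigma$ with the standard scalar product. For $j\in J$, let $R_j$ be the kernel of
$$\Q^\Sigma\longrightarrow E_j(L)\otimes\Q,\qquad m\mapsto\sum_\sigma m_\sigma x_{j\sigma},$$
and let $V_j$ be the orthogonal complement of $R_j$. As a representation of $G$, the space $V_j$ is isomorphic to the image of this map. Since the $x_{j\sigma}$ generate a torsion free group, an element of $G$ acts trivially on $V_j$ if and only if it fixes every $x_{j\sigma}$.

We identify $F\otimes_{K(t)}L$ with $L^\Sigma$ by sending $f\in F$ to the vector $(\sigma(f))_{\sigma\in\Sigma}$.
\end{art}

The next lemma says that the span of the earlier Manin functions contains the whole representation $V_j$ as soon as it contains the single vector $\mu_j$.

\begin{lem}\label{span}
If $j\in J\setminus J_1$, then $V_j\otimes L$ is contained in the $L$-span of the $\mu_i$ with $i\in J_1$ and $i<j$.
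\end{lem}

\proof Let $U\subset L^\Sigma$ be this span. It contains $\mu_j$. Its generators have coordinates in $N:=\overline{M(\tau_1,\dots,\tau_{j-1})}$, so $U^\perp$ is spanned by vectors $c\in N^\Sigma$. Such a vector satisfies $\sum_\sigma c_\sigma\mu_{j\sigma}=0$. Now $\partial_jN=0$, the element $\tau_j$ is transcendental over $N$, and the $x_{j\sigma}$ are defined over $\overline{N(\tau_j)}$. Proposition \ref{kernel} gives $c\in R_j\otimes N$. Hence $U^\perp\subset R_j\otimes L$, and we take orthogonal complements. \qed

\section{Counting branch points}

In this section, we fix $s\in J$ and we put $S_a:=\{j\in J_a\mid j\leq s\}$ for $a=1,2,3$. Let $F'$ be the Galois extension of $K(t)$ generated by the coordinates of the points $x_{j\sigma}$ with $j\in S_2\cup S_3$ and $\sigma\in\Sigma$. Let $\psi:C'\to\PP^1$ be the corresponding cover and let $B\subset\PP^1(K)$ be its set of branch points. We estimate $|B|$ from both sides.

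\begin{prop}\label{upper}
We have $|B|\leq2\sum_{i\in S_1}n_i$.
\end{prop}

\proof Let $V$ be the sum of the $V_j$ with $j\in S_2\cup S_3$. By \ref{representations}, a point $b$ belongs to $B$ if and only if the inertia groups of $\tilde F$ over $b$ act non-trivially on $V$.

The orthogonal projection of $\Q^\Sigma$ onto $V$ commutes with $G$ and has constant entries. So it induces an endomorphism of $F$ which preserves integrality over every local ring of $\PP^1$. We obtain a decomposition
$$\varphi_*\Ocal_C=\Vcal\oplus\Vcal',$$
where the generic fibre of $\Vcal$ becomes $V\otimes L$ after extending scalars to $L$.

The trace form on $F$ corresponds to the standard bilinear form on $L^\Sigma$, which is non-degenerate on $V\otimes L$. Its discriminant on $\Vcal$ is therefore a non-zero section of $(\det\Vcal)^{-2}$. We claim that it vanishes at every $b\in B$. Choose a place of $\tilde F$ over $b$. Evaluating the vector $(\sigma(f))_\sigma$ at this place defines a linear map from the fibre of $\Vcal$ at $b$ to $V\otimes K$, and the trace form on the fibre factors through this map. The image consists of vectors fixed by the inertia group, so it is a proper subspace of $V\otimes K$. As source and target have the same dimension, the map has a kernel. This proves the claim, and we get
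\begin{equation}\label{discriminant}
|B|\leq-2\deg\Vcal.
\end{equation}

The $\mu_i$ with $i\in S_1$ define an injection $\bigoplus_{i\in S_1}\Ocal(-n_i)\to\varphi_*\Ocal_C$. Let $\Ucal$ be the smallest subbundle containing the image. Then $\deg\Ucal\geq-\sum_{i\in S_1}n_i$. By Lemma \ref{span}, we have $\Vcal\subset\Ucal$ and hence $\Ucal=\Vcal\oplus(\Ucal\cap\Vcal')$. Since $(\varphi_*\Ocal_C)(-1)$ has no non-zero global section, $\varphi_*\Ocal_C$ is a sum of line bundles of degree $\leq0$, and so all its subsheaves have degree $\leq0$. We conclude that $\deg\Vcal\geq\deg\Ucal$. Together with \eqref{discriminant}, this proves the proposition. \qed

\begin{prop}\label{lower}
If $S_3\neq\emptyset$, then $\sum_{j\in S_3}n_j\leq3(|B|-2)$.
\end{prop}

\proof The curve $C'$ has a non-constant morphism to an elliptic curve. So $\psi$ is not an isomorphism and $|B|\geq2$.

We consider the vector bundle $\Ecal:=\Omega^1_{\PP^1_K/\Q}(\log B)$ of absolute logarithmic differentials. At a point $b$, it is generated by $\Omega^1_{K/\Q}$ together with $d\pi_b/\pi_b$ if $b\in B$, and together with $d\pi_b$ otherwise. The exact sequence
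$$0\longrightarrow\Omega^1_{K/\Q}\otimes_K\Ocal\longrightarrow\Ecal\longrightarrow\Ocal(|B|-2)\longrightarrow0$$
shows that every subsheaf of $\Ecal$ has degree at most $|B|-2$. Since $\psi$ is \'etale outside $B$, we have
\begin{equation}\label{logarithmic}
\Omega^1_{C'/\Q}\subset\Omega^1_{C'/\Q}(\log\psi^{-1}(B))=\psi^*\Ecal.
\end{equation}
Let $N:=M_{S_2}$. The $L$-subspace of $\Omega^1_{L/\Q}$ spanned by $dN$ is stable under $\Gal(L/K(t))$. Hence it is defined over $K(t)$, and it determines a subbundle $\Ncal$ of $\Ecal$.

\vspace{2mm}
{\it Step 1: $\deg\Ncal\geq0$.}

For $i\in S_2$, we view $E_i$ as a curve over $\Q(\tau_i)$. Then $\Omega^1_{E_i/\Q}$ is an extension of two trivial line bundles, generated by $d\tau_i$ and by $dx/y$. Every $x_{i\sigma}$ is a morphism $C'\to E_i$. By \eqref{logarithmic}, we get a homomorphism
$$\bigoplus_{i\in S_2,\ \sigma\in\Sigma}x_{i\sigma}^*\Omega^1_{E_i/\Q}\longrightarrow\psi^*\Ncal,$$
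which is generically surjective by the definition of $N$. The source has a filtration whose graded pieces are trivial line bundles, so all its quotients have degree $\geq0$. This proves the first step.

\vspace{2mm}
{\it Step 2: For $j\in S_3$, let $a_j(b)$ be the order of vanishing at $b$ of $d\tau_j$ as a section of $\Ecal/\Ncal$. Then}
\begin{equation}\label{zeros}
\sum_{j\in S_3}\sum_b a_j(b)\leq|B|-2.
\end{equation}

The field $N$ is contained in $\overline{M(\tau_i\mid i\in S_2)}$. So the $\tau_j$ with $j\in S_3$ are algebraically independent over $N$, and the sections $d\tau_j$ of $\Ecal/\Ncal$ are linearly independent at the generic point. They define an injection
$$\bigoplus_{j\in S_3}\Ocal\Bigl(\sum_b a_j(b)\,[b]\Bigr)\longrightarrow\Ecal/\Ncal.$$
The inverse image in $\Ecal$ of this subsheaf has degree $\deg\Ncal+\sum_{j,b}a_j(b)$, and this degree is at most $|B|-2$. Now \eqref{zeros} follows from the first step.

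\vspace{2mm}
{\it Step 3: We have $n_j(b)\leq3a_j(b)$ for all $j\in S_3$ and all $b$.}

We write $a:=a_j(b)$ and $\pi:=\pi_b$. The element $\pi^{-a}d\tau_j$ is part of a basis of the stalk of $\Ecal/\Ncal$ at $b$. So there is a linear form $D_0$ on the stalk $\Ecal_b$ which annihilates $\Ncal_b$ and maps $d\tau_j$ to $\pi^a$. We view $D_0$ as a derivation of $K(t)$ and extend it to $L$. By \eqref{logarithmic}, it preserves the local ring $\Ocal_P$ of every point $P$ of $C'$ over $b$.

The derivation $D:=\pi^{-a}D_0$ satisfies $DN=0$ and $D\tau_j=1$. The same is true for $\partial_j$, so $D$ and $\partial_j$ agree on $\overline{N(\tau_j)}$. Since $j\in J_3$, the points $x_{j\sigma}$ are defined over this field. By \ref{Manin map}(a), we conclude that
$$\mu_{j\sigma}=\mu_D(x_{j\sigma}).$$
Choose $U$ and $\zeta$ as in \ref{Manin map}(c) such that the morphism $x_{j\sigma}:C'\to E_j$ maps $P$ into $U$. Then $z:=\zeta(x_{j\sigma})$ and the coefficients $\alpha_i(x_{j\sigma})$ belong to $\Ocal_P$. Moreover,
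$$Dz=\pi^{-a}D_0z,\qquad D^2z=\pi^{-2a}D_0^2z-a\,\pi^{-2a-1}(D_0\pi)(D_0z).$$
The last term is absent for $a=0$, and $2a+1\leq3a$ for $a\geq1$. So \ref{Manin map}(c) gives $\pi^{3a}\mu_{j\sigma}\in\Ocal_P$. As this holds for all $\sigma$ and all $P$ over $b$, the function $\pi^{3a}\mu_j$ is integral over the local ring of $\PP^1$ at $b$. This proves the third step.

\vspace{2mm}
The proposition follows by summing over $j$ and $b$ and using \eqref{zeros}. \qed

\section{Proof of the main theorem}

It remains to choose the index $s$ of the previous section.

\begin{lem}\label{third part}
We have $|J_3|\leq6\,|J_1|$.
\end{lem}

\proof We put $w_j:=-6$ for $j\in J_1$, $w_j:=0$ for $j\in J_2$ and $w_j:=1$ for $j\in J_3$. Let $W_i:=w_1+\dots+w_i$, with $W_0=0$. Suppose that the claim is false, i.e.\ $W_{|J|}>0$. We choose $s$ such that $W_s$ is maximal. Then $W_s>0$, and so $S_3\neq\emptyset$. With $n_0:=0$, summation by parts gives
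$$\sum_{j\in S_3}n_j-6\sum_{i\in S_1}n_i=\sum_{j=1}^sw_jn_j=\sum_{i=1}^s(n_i-n_{i-1})(W_s-W_{i-1})\geq0.$$
On the other hand, Propositions \ref{upper} and \ref{lower} give
$$\sum_{j\in S_3}n_j\leq3|B|-6\leq6\sum_{i\in S_1}n_i-6.$$
This is a contradiction. \qed

\vspace{3mm}
\noindent{\bf Proof of Theorem \ref{main}: \/} By Lemmas \ref{sizes} and \ref{third part}, we have
$$|J|\leq7(k-1)+(4k-2)=11k-9.$$
Corollary \ref{separation}(a) now yields $r\leq(11k-9)+(8k-4)=19k-13$. \qed

\vspace{3mm}
\noindent{\bf Proof of Corollary \ref{moduli}: \/} The first claim follows by applying Theorem \ref{main} to a transcendence basis chosen among the $j$-invariants.

A complex subvariety of $M_g$ of dimension $d$ contains a point $[C]$ whose field of moduli has transcendence degree at least $d$. Suppose that the Jacobian of $C$ is isogenous to a product of elliptic curves. Then $C$ covers all of them. The Jacobian and its polarization are defined over the algebraic closure of the field generated by their $j$-invariants. By Torelli's theorem, the same is true for $C$. The first claim gives $d\leq19k-13$. \qed

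\section{Generalizations and an example}

We first pass from elliptic curves to other factors. A tuple of curves or of polarized abelian varieties is called {\it very general} if its point in the product of the moduli spaces lies on no proper closed subvariety defined over $\overline\Q$.

\begin{cor}\label{general factors}
Let $C$ be a complex curve of gonality $k$. Then $r\leq19k-13$ in each of the following cases:
\begin{itemize}
\item[(a)] $C$ covers every member of a very general $r$-tuple of curves of positive genera.
\item[(b)] $C$ has a morphism to the product $A$ of a very general tuple of polarized abelian varieties, the image lies in no translate of a proper abelian subvariety, and $r=\dim A$.
\end{itemize}
\end{cor}

\proof In (b), the condition on the image means that $H^0(A,\Omega^1_{A/\C})$ injects into $H^0(C,\Omega^1_{C/\C})$, and this is an open condition in families. In both cases, we spread out the data over a variety defined over $\overline\Q$. It follows that every tuple in a non-empty Zariski open subset of the product of the moduli spaces admits a curve with such morphisms and with a map of degree $k$ to $\PP^1$. It suffices to find one tuple in this open set to which Theorem \ref{main} applies.

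For (a), curves which cover an elliptic curve are dense in the moduli space \cite{CP}. A cover deforms along with its target, so we may perturb the tuple until the $r$ elliptic curves are independent.

For (b), choose diagonal period matrices whose $r$ entries define independent elliptic curves. Their orbit under the product of the rational symplectic groups is dense in the product of the Siegel spaces. At every point of the orbit, $A$ is isogenous to the product of these elliptic curves. \qed

\begin{ex}\rm\label{Legendre}
Let $r\geq2$ and let $C$ be the curve with function field
$$\C(x,y_1,\dots,y_r),\qquad y_j^2=x(x-1)(x-\tau_j).$$
It covers every $E_j$. For $i\neq j$, the subfield $\C(x,y_iy_j)$ is generated over $\C(x)$ by a square root of $(x-\tau_i)(x-\tau_j)$, and so it is rational. Hence $C$ has gonality at most $2^{r-1}$.

Let $P=(P_1,\dots,P_r)$ be a point of the image of $C$ in $A:=E_1\times\dots\times E_r$, and let $\xi_j:=[P_j]-[0]$ in $CH_0(E_j)\otimes\Q$. Since $[-P_j]=[0]-\xi_j$, we have
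$$[P]+[-P]=2\sum_{|S|\text{ even}}\xi_S,$$
where $S$ runs through subsets of $\{1,\dots,r\}$ and $\xi_S$ is the exterior product with factors $\xi_j$ for $j\in S$ and $[0]$ for $j\notin S$. The image of $C$ in $E_i\times E_j$ passes through the origin, and its quotient by $-1$ is rational. So the above formula for two factors gives $\xi_i\times\xi_j=0$. We conclude that
$$[P]+[-P]=2[0]\quad\text{in }CH_0(A)\otimes\Q$$
for every such $P$, however large $r$ is. This is the family of zero-cycles mentioned in the introduction.
\end{ex}

\appendix
\section{Linear algebra}

Here we prove the two lemmas used in Proposition \ref{dimension}. All vector spaces have finite dimension.

\begin{art}\rm\label{Rado}
Let $U_1,\dots,U_q$ be subspaces of a vector space such that $\dim\sum_{i\in S}U_i\geq|S|$ for every $S\subset\{1,\dots,q\}$. Then there are linearly independent vectors $u_1\in U_1,\dots,u_q\in U_q$. This is Rado's theorem \cite{Ra}.
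\end{art}

The first lemma combines this with a product of differences, in the manner of the cup-length argument of Berstein and Edmonds \cite{BE}.

\begin{lem}\label{classes}
Let $\phi_1,\dots,\phi_n:W\to T$ be linear maps and let $\varepsilon_1,\dots,\varepsilon_n$ be scalars with $\sum_a\varepsilon_a\bigwedge^q\phi_a=0$ for all $q\geq0$. For a subspace $U$ of $T$, call $a$ and $a'$ congruent if the image of $\phi_a-\phi_{a'}$ lies in $U$. Then there is a $U$ of dimension at most $n-1$ such that the sum of the $\varepsilon_a$ over every congruence class is zero.
\end{lem}

\proof Let $c(U)$ be the number of congruence classes. We choose $U$ such that $\dim U+c(U)$ is minimal. Comparison with the zero subspace gives $\dim U\leq n-1$.

We number the classes $0,\dots,q$, starting with an arbitrary one. Let $\psi_i:W\to T/U$ be the map induced by the members of the $i$-th class and let $e_i$ be the sum of their weights. We have to show that $e_0=0$.

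Let $U_i$ be the image of $\psi_0-\psi_i$. For $S\subset\{1,\dots,q\}$, enlarging $U$ by the $U_i$ with $i\in S$ lowers the number of classes by at least $|S|$. So $\dim\sum_{i\in S}U_i\geq|S|$ by minimality. By \ref{Rado}, there are $w_1,\dots,w_q\in W$ such that the vectors $(\psi_0-\psi_i)(w_i)$ are linearly independent. We consider
$$\sum_{a=0}^qe_a\,\bigl(\psi_a(w_1)-\psi_1(w_1)\bigr)\wedge\dots\wedge\bigl(\psi_a(w_q)-\psi_q(w_q)\bigr).$$
Expanding the products, we get a sum of terms, each of which has a factor of the form $\sum_ae_a\bigwedge_{i\in S}\psi_a(w_i)$. These factors vanish by hypothesis, so the expression is zero. On the other hand, the summands with $a\geq1$ vanish, and the summand with $a=0$ is $e_0$ times a non-zero vector. Hence $e_0=0$. \qed

\begin{lem}\label{average}
Let a finite group $G$ act transitively on a set $\Sigma$. For $\sigma\in\Sigma$, let $\phi_\sigma,\phi'_\sigma:W\to T$ be linear maps of complex vector spaces, with $\sum_\sigma\phi_\sigma=0$. Assume that for every $g\in G$, the images of the maps $\phi_{g\sigma}-\phi'_\sigma$, $\sigma\in\Sigma$, span a space of dimension at most $m$. Then the images of the $\phi_\sigma$ span a space of dimension at most $2m$.
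\end{lem}

\proof Let $H\subset\C^\Sigma$ be the space of vectors with sum zero, endowed with the standard hermitian product. We choose a hermitian product on $W$ and we define
$$\Phi:(H\oplus H)\otimes W\longrightarrow T,\qquad(u,u')\otimes w\mapsto\sum_\sigma\bigl(u_\sigma\phi_\sigma(w)-u'_\sigma\phi'_\sigma(w)\bigr).$$
Since $\sum_\sigma\phi_\sigma=0$, the image of $\Phi$ contains the image of every $\phi_\sigma$. Let $Q$ be the orthogonal projection onto $(\ker\Phi)^\perp$. The orthogonal projection onto $\{(gu,u)\mid u\in H\}\otimes W$ is
$$P_g=\frac12\begin{pmatrix}1&g\\g^{-1}&1\end{pmatrix}\otimes1.$$
By hypothesis, $QP_g$ has rank at most $m$. Its norm is at most $1$, so its trace is at most $m$. As $G$ is transitive, $H$ has no non-zero invariant vector, and therefore the average of the $P_g$ is half the identity. Averaging the traces gives $\frac12\,{\rm rank}\,\Phi\leq m$. \qed

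\end{document}
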